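\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{defn}[teo]{Definition}
\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{teoC}{Theorem C}
\newtheorem{corol}{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\V}{\mathcal V}
\newcommand{\bt}{\mathbf t}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Diff}{\operatorname{Diff}}

\begin{document}

\title[H\"older continuity of Lyapunov exponents]{H\"older continuity of Lyapunov exponents on an open and dense set of conservative partially hyperbolic maps}
\author{Claude}
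\date{Autonomous unpublished manuscript}

\begin{abstract}
We study partially hyperbolic diffeomorphisms that preserve a volume or a symplectic form, with center bundle of any dimension. We prove that all the integrated Lyapunov exponents are locally H\"older continuous on a $C^\infty$ open and dense set. Under a single bunching inequality, the same holds for the center exponents in every $C^r$ topology, $r\geq2$. No accessibility, ergodicity, pinching or periodic point is assumed. Every non-uniformly hyperbolic symplectic map in these classes is approximated by open sets of non-uniformly hyperbolic maps.
\end{abstract}

\maketitle

\section{Introduction}

The Lyapunov exponents of a smooth conservative diffeomorphism determine its metric entropy and, when none of them vanishes, give access to Pesin theory. Since they are defined by a limit in time, it is a basic problem to decide how they react to a small perturbation. Semicontinuity gives a residual set of continuity points in every $C^r$ topology, but not an open one. In the $C^1$ topology, a gap in the spectrum that does not come from a dominated splitting is unstable, by the work of Ma\~n\'e, Bochi and Viana \cite{B,BV}.

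Liang, Marin and Yang \cite{LMY} found a different behavior for $r\geq2$. They considered partially hyperbolic symplectic maps that are accessible, pinched and bunched, and whose center is 2-dimensional. In that class they proved that non-uniform hyperbolicity is $C^r$ open, and that the center exponents are continuous on a $C^r$ open and dense set. Their volume-preserving version also requires a pinching periodic point.

We extend their continuity theorem to all smooth conservative partially hyperbolic maps and to the whole spectrum, and we obtain a H\"older modulus. Exponents are averaged with respect to the volume.

\begin{teoA}
Among partially hyperbolic volume-preserving, or symplectic, diffeomorphisms, all the Lyapunov exponents are locally H\"older continuous on a $C^\infty$ open and dense set.
\end{teoA}

In finite regularity we keep one half of the center bunching condition.

\begin{teoB}
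Let $r\geq2$. Among $u$-bunched partially hyperbolic volume-preserving, or symplectic, diffeomorphisms, the center Lyapunov exponents are locally H\"older continuous on a $C^r$ open and dense set.
\end{teoB}

We also show that every map can be approximated by open sets on which the spectrum is almost the same as its own (Theorem C).

The closest work after \cite{LMY} concerns 2-dimensional bundles. Its authors obtained $C^1$ versions of their results on $C^2$-bounded sets \cite{LMY2}. Backes, Poletti and S\'anchez \cite{BPS} proved openness of non-zero exponents for fiber-bunched $SL(2,\R)$-cocycles over accessible maps. Carrasco, Obata, Saghin and Yang \cite{COSY} proved continuity of the center exponents at $u$-bunched maps with 2-dimensional center that are expanding on average and satisfy a gap condition.

In arbitrary dimension, local H\"older continuity is known for typical fiber-bunched cocycles over hyperbolic maps \cite{DKP}. Barrientos \cite{Ba} proved it for an open and dense set of \emph{random} conservative diffeomorphisms. Burguet, Liao and Tong \cite{BLT}, extending Buzzi, Crovisier and Sarig \cite{BCS}, deduce continuity of the sum of the positive exponents of $C^\infty$ maps from continuity of the entropy, under an entropy gap condition.

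\section{Preliminaries and Statements}

Let $M$ be a closed connected manifold of dimension $d$, with a smooth probability volume $\mu$. If $M$ carries a symplectic form $\omega$, then $\mu$ is the normalized Liouville measure. For $*\in\{\mu,\omega\}$ and $r\in\{2,3,\dots,\infty\}$, let $\Diff^r_*(M)$ be the space of $C^r$ diffeomorphisms preserving $*$.

We call $f$ \emph{partially hyperbolic} if there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ with $E^u\neq0$, a Riemannian metric, and positive continuous functions with $\nu,\widehat\nu<1$ and $\nu<\gamma<\widehat\gamma^{-1}<\widehat\nu^{-1}$, such that unit vectors of the three bundles satisfy
\begin{equation}\label{ph}
|Df\,v^s|<\nu,\qquad \gamma<|Df\,v^c|<\widehat\gamma^{-1},\qquad \widehat\nu^{-1}<|Df\,v^u|.
\end{equation}
Write $d_u=\dim E^u$ and $d_c=\dim E^c$. In the symplectic case we assume, as usual, that $\dim E^s=d_u$. These maps form an open set $PH^r_*(M)\subset\Diff^r_*(M)$.

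\begin{defn}
The map $f$ is \emph{$u$-bunched} if the functions can be chosen with $\widehat\nu<\gamma\widehat\gamma$. We denote by $\mathcal B^r_*(M)$ the open set of $u$-bunched maps in $PH^r_*(M)$.
\end{defn}

Let $\lambda_1(f,x)\geq\dots\geq\lambda_d(f,x)$ be the Lyapunov exponents at $x$. The \emph{center} exponents are those with $d_u<j\leq d_u+d_c$. The map is \emph{non-uniformly hyperbolic} if at almost every point all exponents are non-zero. Put
\[
\lambda_j(f)=\int\lambda_j(f,x)\,d\mu,\qquad \Lambda_i=\lambda_1+\dots+\lambda_i,\qquad L^i_n(f,x)=\log\|\wedge^iDf^n_x\|.
\]
Then $\frac1nL^i_n(f,x)\to\Lambda_i(f,x)$ almost everywhere, and $\Lambda_0=\Lambda_d=0$.

\begin{defn}
A function $\lambda$ is \emph{locally H\"older} on an open set if every point of that set has a $C^r$ neighborhood on which $|\lambda(g)-\lambda(g')|\leq C\dist_{C^1}(g,g')^\alpha$ for some $C,\alpha>0$.
\end{defn}

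The precise statements are as follows. In all of them $*\in\{\mu,\omega\}$.

\begin{teoA}
There is a $C^\infty$ open and dense subset of $PH^\infty_*(M)$ on which $\lambda_1,\dots,\lambda_d$ are locally H\"older.
\end{teoA}

\begin{teoB}
For $2\leq r\leq\infty$, there is a $C^r$ open and dense subset of $\mathcal B^r_*(M)$ on which $\lambda_{d_u+1},\dots,\lambda_{d_u+d_c}$ are locally H\"older.
\end{teoB}

The classes studied in \cite{LMY} are open subsets of $\mathcal B^r_*(M)$ consisting of ergodic maps, so Theorem B contains Theorems B and D of that paper.

We treat two settings together:
\begin{itemize}
\item[(S)] $r=\infty$, $f\in PH^\infty_*(M)$ and $I=\{0,\dots,d\}$;
\item[(B)] $2\leq r\leq\infty$, $f\in\mathcal B^r_*(M)$ and $I=\{d_u,\dots,d_u+d_c\}$.
\end{itemize}

\begin{teoC}
Assume \emph{(S)} or \emph{(B)} and let $\epsilon>0$. Every $C^r$ neighborhood of $f$ contains a non-empty open set $\mathcal N$ for which there are $C,b>0$ with the following property. For $g\in\mathcal N$ and $n\geq1$, outside a set of measure at most $Ce^{-bn}$,
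\[
\tfrac1nL^i_n(g,x)\leq\Lambda_i(f)+\epsilon\quad(0\leq i\leq d),\qquad
\tfrac1nL^i_n(g,x)\geq\Lambda_i(f)-\epsilon\quad(i\in I).
\]
\end{teoC}

By the Borel--Cantelli lemma, $|\lambda_j(g,x)-\lambda_j(f)|\leq2\epsilon$ almost everywhere whenever $j-1,j\in I$. This gives the following corollary.

\begin{corol}
Assume \emph{(S)} or \emph{(B)}. If all $\lambda_j(f)$ are non-zero, then $f$ is $C^r$-approximated by open sets of non-uniformly hyperbolic maps. In the symplectic case this applies as soon as $f$ has no zero exponent on some set of positive measure.
\end{corol}

We do not prove continuity at \emph{every} accessible center bunched map, which would be the analogue in any center dimension of Viana's conjecture \cite[Conjecture~1]{LMY}. Nor do we prove that the whole set of non-uniformly hyperbolic maps is open.

\subsection{Strategy of the proof}

A Lyapunov sum drops when vectors fall into the slow directions of the future derivative. To prevent this, we compose $f$ with independent random conservative maps supported in balls of radius $\rho$. The stabilizing effect of absolutely continuous noise on exponents is known from Ledrappier and Young \cite{LY}. Here, however, the parameters are drawn only once, and the result is a single diffeomorphism.

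On an unstable disc, most orbit segments of length comparable to $\log(1/\rho)$ visit some ball exactly once, so we can integrate over its parameter. A similar device is used for random Cayley graphs \cite{AR}. After an initial period, each ball affects only a small part of the disc, and this makes the estimates extremely concentrated. There are few unstable discs at the relevant precision, so one choice of parameters works for all of them (Section 4).

In Section 5 this shows that the derivative grows at almost the rate predicted by a Birkhoff sum. In setting (S) there are no holonomies, and we replace them by Taylor polynomials, in the spirit of Yomdin \cite{Y}. In Section 6 the same perturbations, made at many scales, control the Birkhoff sums. There we combine an $L^2$ estimate, in the spirit of Tsujii \cite{T}, with the asymptotic strong Feller argument of Hairer and Mattingly \cite{HM}. The passage from large deviations to H\"older continuity in Section 7 follows an idea of Goldstein and Schlag \cite{GS}.

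\section{Unstable Leaves}

Fix $f\in PH^2_*(M)$. Choose a smooth metric satisfying \eqref{ph} for which the splitting is almost orthogonal, and embed $M$ isometrically in some $\R^D$. Multivectors are regarded as elements of $\wedge^i\R^D$, and derivatives are extended by zero on normal spaces. Let $\V$ be a small neighborhood of $f$ in $\Diff^2_*(M)$.

Fix $\theta\in(\max\widehat\nu,1)$ and $\Gamma\geq2+|\log\theta|$ such that, for $g,g'\in\V$ and all $i$, we have $\|\wedge^iDg^{\pm1}\|\leq e^{\Gamma-1}$ and, for $n\geq1$,
\begin{equation}\label{lip}
\dist(g^nx,g'^nx')+\|\wedge^iDg^n_x-\wedge^iDg'^n_{x'}\|\leq e^{\Gamma n}\big(\dist(x,x')+\dist_{C^1}(g,g')\big).
\end{equation}
Constants $C$ are uniform on $\V$. Except in large deviation bounds $Ce^{-bn}$, they do not depend on the small scale $\rho$ used below.

\subsection{Distortion}

We use standard facts from \cite{HPS} and \cite[Chapter 11]{BDV}. Let $g\in\V$, and let $W$ be an unstable leaf of some map of $\V$, or a forward $g$-iterate of such a leaf. Then $W$ is tangent to a narrow cone around $E^u$ and has uniformly bounded curvature. The map $g^{-1}\colon gW\to W$ contracts lengths by $\theta$, and the logarithm of the Jacobian of $g^{-n}\colon g^nW\to W$ is $C$-Lipschitz for all $n$.

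Let $W_R(x)$ be the intrinsic ball, and let $X^\xi$ be the intrinsic $\xi$-neighborhood of $X\subset W$. Put
\[
|X|_R=\sup_{x\in W}R^{-d_u}\vol(X\cap W_R(x)),\qquad |X|=|X|_1.
\]

A \emph{Gibbs $u$-state} is an invariant probability with absolutely continuous conditional measures on unstable leaves. The volume $\mu$ is one, and so is almost every ergodic component of a Gibbs $u$-state. The conditional densities, in foliation boxes of fixed size, are uniformly bounded above and below. In particular, for Borel sets $Z$,
\begin{equation}\label{ac}
\mu(Z)\leq C\sup\{|Z\cap W|: W\text{ an unstable leaf of }g\}.
\end{equation}
If $\vol_p$ is the normalized volume on any unit ball of an unstable leaf of $g$, then all accumulation points of $\frac1p\sum_{l<p}g^l_*\vol_p$ are Gibbs $u$-states.

\begin{lemma}\label{product}
Let $X\subset W$, $Y\subset g^nW$ and $R,\xi\in(0,1]$ with $\theta^nR\leq\xi$. Then
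$|X\cap g^{-n}Y|\leq C_0|X^\xi|\,|Y|_R$, where $C_0$ depends only on $\V$.
\end{lemma}

\begin{proof}
Take a maximal $R$-separated subset $\{y\}$ of $g^n(X\cap W_1(x))$. The $R$-balls around these points cover that set. The preimages of the $R/2$-balls are disjoint and lie in $X^\xi\cap W_2(x)$. By bounded distortion,
\[
\vol g^{-n}(Y\cap W_R(y))\leq C|Y|_R\vol g^{-n}W_{R/2}(y).
\]
Now sum over $y$.
\end{proof}

\begin{lemma}\label{freq}
For every $\epsilon>0$ there is $\eta>0$ such that, for all $p\geq1$ and $\xi\in(0,1]$, there are $C,b>0$ with the following property. If $g\in\V$ and the sets $X_j\subset g^{jp}W$ satisfy $|X_j^\xi|\leq\eta$, then
\[
\big|\{x\in W:\ g^{jp}x\in X_j\text{ for at least }\epsilon n\text{ indices }0\leq j<n\}\big|\leq Ce^{-bn}.
\]
\end{lemma}

\begin{proof}
Choose $\eta$ with $(C_0\eta)^\epsilon\leq1/4$, and $q$ with $\theta^{qp}\leq\xi$. A point of the set has $l=\lceil\epsilon n/q\rceil$ such indices in one residue class modulo $q$. There are at most $q2^{n/q+1}$ choices for them. By Lemma \ref{product}, applied repeatedly starting from the last index, each choice contributes at most $C(C_0\eta)^l\leq C4^{-n/q}$.
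\end{proof}

Near $x$, the unstable leaf of a map of $\V$ is an orthogonal graph over its tangent space $E^u_x\subset\R^D$. Let $\Sigma_x$ be the graph parametrization, with $\Sigma_x(0)=x$. Let $\D$ be the unit ball of $\R^{d_u}$, with normalized Lebesgue measure $\Leb$. A \emph{disc of radius $\kappa$} is a map
\[
\sigma\colon\D\to M,\qquad \sigma(z)=\Sigma_x(\kappa\,\iota z),
\]
where $\kappa$ is small and $\iota\colon\R^{d_u}\to E^u_x$ is a linear isometry.

\begin{lemma}\label{rec}
Let $\sigma$ be a disc of radius $\kappa$ of some map of $\V$, and let $g\in\V$.
\begin{enumerate}
\item[(a)] If $R\leq1$ and $\theta^nR\leq\kappa$, then $\Leb\{z:g^n\sigma(z)\in Y\}\leq C|Y|_R$. For a ball of $M$ of radius $\eta$, this measure is at most $C\eta/R$.
\item[(b)] If $\theta^n\leq\kappa$ and $0\leq n'<n$, then $\Leb\{z:\dist(g^n\sigma(z),g^{n'}\sigma(z))\leq\eta\}\leq C\eta$.
\end{enumerate}
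\end{lemma}

\begin{proof}
Part (a) follows from Lemma \ref{product}, with $X=\sigma(\D)$ and $\xi=\kappa$, and from the curvature bound. For (b), let $Y=\{y\in g^nW:\dist(y,g^{n'-n}y)\leq\eta\}$. Suppose that $y,y'\in Y$ are at intrinsic distance $t$, smaller than a suitable uniform constant. Then $\theta^{1/2}t\leq\dist(y,y')\leq2\eta+\theta t$, so $t\leq C\eta$. Hence $|Y|\leq C\eta$, and (a) applies.
\end{proof}

\subsection{Lifted leaves}\label{lift}

Suppose that $f$ is $u$-bunched and $d_u\leq i\leq d_u+d_c$, with $i\leq d/2$ in the symplectic case. Let $\widehat M$ be the compact bundle of unit decomposable $i$-vectors, required to be isotropic in the symplectic case. Each $g\in\V$ induces a $C^1$ diffeomorphism $\widehat g$ of $\widehat M$.

The oriented planes $V$ with $E^u_g\subset V\subset E^c_g\oplus E^u_g$ form a compact invariant set $\mathcal K_g$, which attracts a neighborhood by domination. It projects onto $M$. In the symplectic case this is because $E^u$ is isotropic with symplectic orthogonal $E^c\oplus E^u$.

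At $V\in\mathcal K_f$, the derivative along the fiber is given by the natural action on $\operatorname{Hom}(V,TM/V)$. Its norm is at most $(\gamma\widehat\gamma)^{-1}<\widehat\nu^{-1}$. Hence $T\widehat M$ has a dominated splitting over $\mathcal K_f$ into the preimage of $E^s\oplus E^c$ and a bundle that projects isomorphically onto $E^u$. Choose a metric that makes this splitting almost orthogonal and gives small weight to the fibers. Then $D\widehat f$ has norm less than $\tau\widehat\nu^{-1}$ on the first bundle, for some $\tau<1$. These properties persist for $g\in\V$.

By \cite{HPS}, $\mathcal K_g$ is laminated by strong unstable manifolds of $\widehat g$. They are graphs of uniformly Lipschitz sections over the unstable leaves of $g$, and we call them \emph{lifted leaves}. They encode the usual unstable holonomy. A disc $\sigma$ centered at $x$, together with $\widehat x\in\mathcal K_g$ above $x$, defines a \emph{lifted disc} $\widehat\sigma=(\sigma,w)$.

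The next lemma also holds for ordinary discs, with no bunching assumption. For them, take $\widehat M=M$ and $\widehat g=g$.

\begin{lemma}\label{stab}
There is $\Gamma'>0$ such that the following holds for small $\rho$. Let $\widehat\sigma,\widehat\sigma'$ be lifted discs of radius $\kappa\leq\rho$, defined by $(g,\widehat x,\iota)$ and $(g',\widehat x',\iota')$. Let $n\geq1$ and $\zeta\leq\rho e^{-\Gamma'n}$. Suppose that $(\widehat x,\iota)$ and $(\widehat x',\iota')$ are $\zeta$-close, and that $g^{-1},g'^{-1}$ are $\zeta$-close in $C^1$ on $B(g^{-l}x,4\rho)$ for $0\leq l<n$. Then $\|\widehat\sigma-\widehat\sigma'\|_\infty\leq C\tau^n$.
\end{lemma}

\begin{proof}
Let $\widehat y=\widehat\sigma'(z)$. By induction on $l\leq n$, the points $\widehat g^{-l}\widehat x$ and $\widehat g'^{-l}\widehat x'$ are $C^l\zeta$-close, and so are $\widehat g^{-l}\widehat y$ and $\widehat g'^{-l}\widehat y$. If $\Gamma'$ is large, it follows that
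\[
\dist(\widehat g^{-l}\widehat y,\widehat g^{-l}\widehat x)\leq C\rho\prod_{j=1}^l\widehat\nu(g^{-j}x),\qquad 0\leq l\leq n.
\]
Now iterate forward from time $-n$. At each step, the distance to the local lifted leaf through the orbit of $\widehat x$ is multiplied by at most $\tau\widehat\nu^{-1}$, since it is realized in a direction normal to that leaf. So $\widehat y$ is within $C\tau^n$ of a point of the local lifted leaf of $\widehat x$. The graph coordinate of that point differs from $\kappa\iota z$ by at most $C(\tau^n+\zeta)$, which proves the lemma.
\end{proof}

\section{Random Perturbations}

Fix an integer $k\geq3$. For small $\rho>0$ put
\[
\delta=\rho^k,\qquad \ell=\log(1/\rho),\qquad c=\frac{|\log\theta|}{10\Gamma},\qquad m=\Big\lceil\frac{2\ell}{|\log\theta|}\Big\rceil .
\]
Thus $c\leq1/10$ and $\theta^m\leq\rho^2$.

The Lie algebra of $SL(d,\R)$, and that of the symplectic group, has a basis $(X_l)$ with $X_l^2=0$. The polynomial map $U(\alpha)=\prod_l(\mathrm{Id}+\alpha_lX_l)$ parametrizes a neighborhood of the identity in the group. Cutting off primitive forms, or Hamiltonians, we obtain conservative vector fields supported in $B(0,4)\subset\R^d$ that agree on $B(0,3)$ with the fields $X_lz$ and with the constant coordinate fields. Composing their flows gives a smooth family $\phi_t$, $t=(\alpha,b)$, of conservative maps supported in $B(0,4)$, such that $\phi_0=\mathrm{id}$ and
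\[
\phi_t(z)=U(\alpha)z+b\qquad\text{for }|z|\leq2\text{ and small }t.
\]

From a fixed finite atlas of Moser, or Darboux, charts $\Psi$, choose charts $\psi_j(z)=\Psi(p_j+\rho z)$ defined on $B(0,5)$, for $1\leq j\leq J\leq C\rho^{-d}$. We require that each ball of radius $\rho$ meets at most $C$ of the sets $B_j=\psi_j(B(0,5))$, and that there is a $C/\rho$-Lipschitz partition of unity $(\chi_j)$ with $\chi_j$ supported in $\psi_j(B(0,1))$.

For $\bt=(t_j)$, let $h_\bt$ be the composition of the maps $\psi_j\phi_{t_j}\psi_j^{-1}$, in a fixed order. We choose all the $\alpha_j$ and $b_j$ independently. The coordinates of $\alpha_j$ are uniform in $[-\delta,\delta]$, and $b_j$ has density $\varpi(b)=\delta^{-d}\varpi_0(b/\delta)$, where $\varpi_0$ is a fixed smooth density supported in the unit ball. Locally $h_\bt$ has a bounded number of non-trivial factors. Therefore, in charts,
\begin{equation}\label{size}
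\|D^l(h_\bt-\mathrm{id})\|\leq C_l\,\delta\rho^{1-l}\quad(l\geq0),\qquad\text{so that}\qquad \dist_{C^k}(h_\bt,\mathrm{id})\leq C\rho.
\end{equation}

We study the random map $g_\bt=f_1\circ h_\bt\circ f_2\in\V$. Here $f_1,f_2\in\Diff^2_*(M)$ are $C^2$-close to $f$ and to the identity respectively, and $f_2$ moves points by at most $\rho^2$. All estimates are uniform in $f_1,f_2$. The construction has two basic properties.
\begin{itemize}
\item[(P1)] If $y\notin B_j$, then the germ of $g_\bt$ at $y$ does not depend on $t_j$.
\item[(P2)] Near the support of $\chi_j$ we have $g_\bt=g'\circ\psi_j\circ(U(\alpha_j)\cdot+\,b_j)\circ\psi_j^{-1}\circ g''$, where $g',g''$ are conservative, $C^2$-bounded and independent of $t_j$.
\end{itemize}

We first show that there are few unstable discs.

\begin{lemma}\label{net}
Fix $\kappa\leq\rho$. Consider all the discs, or all the lifted discs, of radius $\kappa$ of all maps $g\in\V$ within $C^1$ distance $e^{-\ell^4}$ of some $g_\bt$. For small $\rho$, this family contains an $e^{-\ell^2}$-dense subset, in the uniform norm, with at most $\exp(\ell^8)$ elements.
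\end{lemma}

\begin{proof}
Let $n=\lceil\ell^3\rceil$ and $\zeta=e^{-\ell^4}$. We attach a label to each disc. It records the set of $j$ such that $B_j$ meets one of the balls $B(g^{-l}x,10e^\Gamma\rho)$, $1\leq l\leq n$. It also records $(\widehat x,\iota)$ and the $t_j$ for these indices, with precision $\zeta$. There are at most $Cn$ such indices, and hence at most $\exp(C\ell^7)$ labels. By (P1), two discs with the same label satisfy the hypotheses of Lemma \ref{stab}, with $C\zeta$ in place of $\zeta$. Choose one disc for each label that occurs.
\end{proof}

Let $m_0=\lceil3c\ell/|\log\theta|\rceil\leq m$ and fix $x_*\in M$. We call $j$ \emph{frozen} if $B_j$ meets $B(g_{\mathbf 0}^lx_*,\rho^{1/2})$ for some $0\leq l<m_0$. By \eqref{lip} and the choice of $c$, for every $\bt$, any orbit $(x_l)$ starting in $B(x_*,10\rho)$ stays in these balls for $l<m_0$. Consequently:
\begin{itemize}
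\item[(P3)] If a point of $B_j$ is at distance more than $\rho^{1/3}$ from $x_0,\dots,x_{m_0-1}$, then $j$ is not frozen.
\end{itemize}
We write $\mathbb E_*$ for the expectation conditional on the frozen parameters.

\begin{lemma}\label{conc}
Fix one or two discs in $B(x_*,10\rho)$ of radius $\kappa\in[\rho^{1+2c},\rho]$, and let $n\leq\ell^2$. Let $a_j(\bt)$ be the total $\Leb$-measure of the points of these discs whose $g_\bt$-orbit meets $B_j$ before time $n$. Let $Z(\bt)$ be a bounded Borel function that changes by at most $2a_j(\bt)$ when only $t_j$ is changed. Then, for small $\rho$,
\[
\mathbb P\big(Z>\mathbb E_*Z+\rho^{c/4}\big)\leq\exp(-\rho^{-c/4}).
\]
\end{lemma}

\begin{proof}
We use \cite[Theorem 6.7]{BLM}. It states that if $Z$ is a function of independent variables, $Z_j$ is its infimum over the $j$th variable, and $\sum_j(Z-Z_j)^2\leq v$ everywhere, then $\mathbb P(Z>\mathbb EZ+t)\leq e^{-t^2/2v}$.

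Bounded overlap gives $\sum_ja_j\leq Cn$. If $j$ is not frozen, then $B_j$ can only be visited at times $l\geq m_0$. Lemma \ref{rec}(a) with $R=\rho^{1-c}$ then gives $a_j\leq Cn\rho^c$. So, after fixing the frozen parameters, we may take $v=Cn^2\rho^c$.
\end{proof}

\section{Growth of the Derivative}

\begin{prop}\label{growth}
Assume \emph{(S)} or \emph{(B)}. Let $\epsilon>0$ and let $\mathcal N_0$ be a $C^r$ neighborhood of $f$. There is $a>0$ such that, for every large $N$, there are a non-empty open set $\mathcal N\subset\mathcal N_0$ within $C^1$ distance $e^{-aN}$ of $f$, and constants $C,b>0$, with
\[
\mu\Big\{x:\ L^i_{nN}(g,x)<\sum_{j<n}L^i_N(g,g^{jN}x)-\epsilon nN\Big\}\leq Ce^{-bn}
\]
for all $g\in\mathcal N$, $i\in I$ and $n\geq1$.
\end{prop}

The proof occupies this section. We may assume $\epsilon<1$, and it suffices to obtain the estimate with a fixed multiple of $\epsilon$. The cases $i=0,d$ are trivial. In the symplectic case $L^i_n-L^{d-i}_n$ is uniformly bounded, so we assume $i\leq d/2$ there.

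Let $\mathcal W=\wedge^iTM$ if $*=\mu$. If $*=\omega$, let $\mathcal W\subset\wedge^iTM$ be the subbundle spanned by the isotropic decomposable vectors. Its model fiber $\mathcal W_0\subset\wedge^i\R^d$ is an irreducible representation of the corresponding group. For a matrix $B$ in the group, the norm of $\wedge^iB$ is attained on $\mathcal W_0$. In the symplectic case this follows from the symplectic singular value decomposition.

We use the Remez inequality \cite{BG}: a non-zero vector-valued polynomial $P$ of degree at most $s$, on a fixed ball or cube, satisfies
\begin{equation}\label{remez}
\Leb\{|P|\leq\eta\sup|P|\}\leq C\eta^{1/s}.
\end{equation}

Take $f_1=f$ and $f_2=\mathrm{id}$, and take $k$ so large that $g_\bt\in\mathcal N_0$ for small $\rho$. Set
\[
\rho=e^{-aN},\qquad \kappa=\rho^{1+2c},\qquad \kappa_1=\rho^{1+c}.
\]
Here $a>0$ is so small that, for large $N$,
\begin{equation}\label{a}
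e^{2\Gamma m}\leq e^{\epsilon N/4},\qquad \rho^{-d}\delta^{-d^2-d}e^{-\epsilon N/(2d^3)}\leq\rho .
\end{equation}
In particular $m<N$, and so $\theta^N\kappa_1\leq\kappa$. We say that $v\in\mathcal W_x$ is \emph{$\epsilon$-slow for $g$} if
\[
|\wedge^iDg^N_x\,v|<e^{-\epsilon N}\|\wedge^iDg^N_x\|\,|v|.
\]

\subsection{A fixed field of multivectors}

\begin{lemma}\label{slow}
Let $\sigma$ be a disc of radius $\kappa$, and let $w(z)\in\mathcal W_{\sigma(z)}$ be continuous. For large $N$, with probability at least $1-\exp(-\rho^{-c/4})$,
\[
Z:=\Leb\{z:\ w(z)\text{ is $\epsilon$-slow for }g_\bt\}\leq2\rho^{c/4}.
\]
\end{lemma}

\begin{proof}
By (P1), Lemma \ref{conc} applies with $x_*=\sigma(0)$. So it is enough to prove that $\mathbb E_*Z\leq CN\rho^{1/3}$. Write $x_l=g_\bt^l\sigma(z)$. By Lemma \ref{rec}(b), outside a set of $z$ of measure $CN\rho^{1/3}$, the point $x_m$ is at distance more than $\rho^{1/3}$ from all other $x_l$, $l<N$. By (P3), there is then a non-frozen $j$ such that
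\begin{equation}\label{once}
\chi_j(x_m)>0\quad\text{and}\quad x_l\notin B_j\ \text{ for }0\leq l<N,\ l\neq m.
\end{equation}

Fix $z$, such an index $j$, and all parameters except $t_j=(\alpha,b)$. By (P1) and (P2), whenever \eqref{once} holds we have
\[
(Dg_\bt^N)_{x_0}=\mathsf B(p)\,U(\alpha)\,\mathsf C,\qquad p=U(\alpha)p_0+b.
\]
The point $p_0$, the linear map $\mathsf C$ and the function $\mathsf B(\cdot)$ do not depend on $t_j$. We have cancelled the scalar factors $\rho^{\pm1}$ coming from the chart. Thus $\|\wedge^i\mathsf C^{\pm1}\|\leq Ce^{\Gamma m}$, and all three factors are symplectic if $*=\omega$.

We may assume $w(z)\neq0$. Let $v\in\mathcal W_0$ be the unit vector in the direction of $\wedge^i\mathsf C\,w(z)$. For each $p$ there is a unit functional $\varphi_p$ on $\mathcal W_0$ such that $|\wedge^i\mathsf B(p)v'|\geq C^{-1}\|\wedge^i\mathsf B(p)\|\,|\varphi_p(v')|$ for all $v'\in\mathcal W_0$. If $w(z)$ is $\epsilon$-slow, then
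\begin{equation}\label{small}
|\varphi_p(\wedge^iU(\alpha)v)|\leq Ce^{2\Gamma m-\epsilon N}\leq e^{-\epsilon N/2}.
\end{equation}

For fixed unit $\varphi$ and $v$, the function $\alpha\mapsto\varphi(\wedge^iU(\alpha)v)$ is a polynomial of degree at most $d^3$. It is non-zero by irreducibility. By compactness, its supremum on the unit cube is bounded below uniformly in $\varphi$ and $v$. The pair $(\alpha,p)$ has density at most $C\delta^{-d^2-d}$, supported in a bounded set. By \eqref{remez} and Fubini's theorem, \eqref{once} and \eqref{small} hold together with probability at most $C\delta^{-d^2-d}e^{-\epsilon N/(2d^3)}$. By \eqref{a}, the sum over $j$ is at most $C\rho$.
\end{proof}

\subsection{The fields that must be tested}

Fix $L\geq2\Gamma/\epsilon+3$ and an integer $s\geq2$ with $acs\geq2L$. Let $\mathcal F$ be the set of $g\in\Diff^r_*(M)$ at distance less than $e^{-\ell^4}$ from some $g_\bt$. We use the $C^2$ distance in setting (B) and the $C^{s+2}$ distance in setting (S).

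We will define a family of \emph{test pairs} $(\sigma,w)$, where $\sigma$ is a disc of radius $\kappa$ and $w$ is a section of $\mathcal W$ along it, with the following properties.
\begin{itemize}
\item[(T1)] $|w|\leq1$, $w$ is $C$-Lipschitz, and $\Leb\{|w|<e^{-N}\}\to0$ uniformly as $N\to\infty$.
\item[(T2)] The family has a $Ce^{-LN}$-dense subset with at most $\exp(\ell^8)$ elements.
\end{itemize}

In setting (B), the test pairs are the lifted discs of radius $\kappa$ of the maps in $\mathcal F$. Then (T1) is clear and (T2) follows from Lemma \ref{net}.

Consider setting (S). By \eqref{size}, the maps $g\in\mathcal F$ and their inverses are bounded in $C^{s+2}$ after distances are multiplied by $\rho^{-1}$. The unstable manifold theorem, applied in this rescaled metric, gives $\|D^l\Sigma_x\|\leq C\rho^{1-l}$ for $1\leq l\leq s+1$. For a smooth section $v$ of $\mathcal W$ and $t\leq\kappa_1$, put
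\[
\|v\|_{x,t}=\max_{0\leq l\leq s}\ t^l\sup_{|z|\leq t}\|D^l(v\circ\Sigma_x)(z)\|.
\]
This is non-decreasing in $t$. We claim that, for large $N$,
\begin{equation}\label{step}
\|g_*v\|_{gx,t}\leq e^\Gamma\|v\|_{x,\theta t},\qquad\text{and hence}\qquad\|g^N_*v\|_{g^Nx,\kappa_1}\leq e^{\Gamma N}\|v\|_{x,\kappa}.
\end{equation}
Indeed, $(g_*v)\circ\Sigma_{gx}=G\cdot(v\circ\Sigma_x\circ\Phi)$, where $\Phi=\Sigma_x^{-1}g^{-1}\Sigma_{gx}$ and $G$ is given by $\wedge^iDg$. We have
\[
\Phi(0)=0,\quad \|D\Phi\|\leq\theta,\quad \|G\|\leq e^{\Gamma-1},\quad \|D^lG\|+\|D^{l+1}\Phi\|\leq C\rho^{-l}.
\]
Expand $t^lD^l$ of this product. One term is at most $e^{\Gamma-1}\|v\|_{x,\theta t}$. In every other term a derivative falls on $G$ or on $D\Phi$, so that term is at most $C(t/\rho)\|v\|_{x,\theta t}$. Since $t/\rho\leq\rho^c\to0$, the claim follows.

We call $v$ \emph{flat at $x$} if $\|v\|_{x,\kappa}\leq e^{-LN}\|v\|_{x,\kappa_1}$. The test pairs are
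\[
(\sigma,w)=\big(\sigma,\ v\circ\sigma/\|v\|_{x,\kappa}\big),
\]
where $\sigma$ is a disc of radius $\kappa$ of some $g\in\mathcal F$, centered at a point $x$ at which $v$ is not flat. For such a pair,
\[
\|w\|_{C^s}=1,\qquad\|D^sw\|\leq\rho^{cs}e^{LN}\leq e^{-LN},\qquad\|D^s\sigma\|\leq C\kappa^s\rho^{1-s}\leq e^{-LN}.
\]
So $\sigma$ and $w$ are within $e^{-LN}$ of their Taylor polynomials of degree $s-1$, whose coefficients are bounded. This gives (T2), even with $e^{CN}$ elements. The Taylor polynomial of $w$ has $C^s$ norm at least $1/2$, so \eqref{remez} gives (T1).

\subsection{Proof of Proposition \ref{growth}}

Since $\ell^8=o(\rho^{-c/4})$, there is a parameter $\bt$ for which the conclusion of Lemma \ref{slow} holds for every pair of the finite set in (T2), and for every $i$ under consideration. Let $\mathcal N\subset\mathcal F\cap\mathcal N_0$ be an open neighborhood of $g_\bt$ within $C^1$ distance $e^{-\ell^4}$ of it. By \eqref{size}, $\mathcal N$ lies within $C^1$ distance $\rho$ of $f$.

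Fix $g\in\mathcal N$ and an unstable leaf $W$ of $g$. Let $v$ be a lifted leaf over $W$ in setting (B), and a smooth section of $\mathcal W$ in setting (S). Let $X(v)$ be the set of $x\in W$ at which $v$ is not flat and $v(x)$ is $2\epsilon$-slow for $g$. In setting (B), no point counts as flat. Put $\xi=e^{-N^2}$. We claim that
\begin{equation}\label{X}
|X(v)^\xi|\to0\quad\text{as }N\to\infty,\text{ uniformly in }g,\ W,\ v.
\end{equation}

Take $x\in X(v)$, the corresponding test pair $(\sigma,w)$, and a $Ce^{-LN}$-close pair $(\sigma_0,w_0)$ of the finite set. Suppose that $|z|\leq1/2$, $|w(z)|\geq e^{-N}$ and $\sigma(z)\in X(v)^\xi$. Then $w(z')$ is $2\epsilon$-slow for $g$, for some $z'$ with $|z-z'|\leq\xi/\kappa$.

Replace $g,\sigma(z'),w(z')$ by $g_\bt,\sigma_0(z),w_0(z)$ in the quotient
\[
|\wedge^iDg^Nw|\,\big/\,\big(\|\wedge^iDg^N\|\,|w|\big).
\]
By \eqref{lip}, the numerator and the denominator change by at most $Ce^{(\Gamma-L)N}$, while the denominator is at least $e^{-\Gamma N}/2$. So the quotient changes by at most $Ce^{-3N}$, and $w_0(z)$ is $\epsilon$-slow for $g_\bt$. By (T1) and the choice of $\bt$, the proportion of $W_{\kappa/2}(x)$ occupied by $X(v)^\xi$ tends to zero. Now let $x$ range over a maximal $\kappa/4$-separated subset of $X(v)$. These balls cover $X(v)^\xi$ with bounded overlap, which proves \eqref{X}.

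In setting (B), choose a lifted leaf $v_0$ over $W$ and let $v_j$ be its image under $\widehat g^{jN}$. In setting (S), fix finitely many smooth sections of $\mathcal W$ such that at every point one of them has norm at least $1$. Let $v_0$ be any of them, put $v_j=g_*^{jN}v_0$, and consider points $x$ with $|v_0(x)|\geq1$.

In setting (S), flat times are rare along \emph{every} such orbit. Let $F$ be the number of $j<n$ for which $v_j$ is flat at $g^{jN}x$. By \eqref{step},
\[
e^{-\Gamma nN}\leq|v_n(g^{nN}x)|\leq\|v_n\|_{g^{nN}x,\kappa_1}\leq Ce^{\Gamma nN-FLN}.
\]
Hence $F\leq\epsilon n+1$.

In both settings, \eqref{X} allows us to apply Lemma \ref{freq} with $p=N$ and $X_j=X(v_j)$, once $N$ is large. Outside a set $Y\subset W$ with $|Y|\leq Ce^{-bn}$, the vector $v_j(g^{jN}x)$ is therefore $2\epsilon$-slow for at most $2\epsilon n+1$ indices $j<n$. At each of these, its logarithmic growth under $g^N$ is at least $L^i_N(g,g^{jN}x)-2\Gamma N$. At every other index it is at least $L^i_N(g,g^{jN}x)-2\epsilon N$. Adding these inequalities, we get
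\[
L^i_{nN}(g,x)\geq\sum_{j<n}L^i_N(g,g^{jN}x)-(2+4\Gamma)\epsilon nN-CN.
\]
Together with \eqref{ac}, this proves the proposition. \qed

\section{Gibbs $u$-states and Birkhoff sums}

To use Proposition \ref{growth} we must control Birkhoff sums. Write $S^g_n\varphi=\sum_{l<n}\varphi\circ g^l$.

\begin{prop}\label{base}
Let $f\in PH^r_*(M)$ and $\epsilon>0$, and fix finitely many continuous functions $\varphi$. Every $C^r$ neighborhood of $f$ contains a non-empty open set on which, for each of these functions and with uniform $C,b>0$,
\[
\mu\Big\{\Big|\tfrac1nS^g_n\varphi-\int\varphi\,d\mu\Big|>\epsilon\Big\}\leq Ce^{-bn}\qquad(n\geq1).
\]
\end{prop}

We return to the general random maps $g_\bt=f_1h_\bt f_2$ of Section 4.

\subsection{Two nearby discs}

The images of two nearby discs become almost indistinguishable at any prescribed scale $\rho^{2K}$. It is essential that $K_0$ below does not depend on $K$.

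\begin{lemma}\label{two}
There is $K_0\geq2$, depending only on $k$ and $\V$, with the following property. Let $K\geq1$ be an integer, $q=8Kd+4$ and $n=qm+1$. Let $\mathcal P$ be a Borel partition of $M$ into sets of diameter at most $\rho^{2K}$ and measure at least $\rho^{2Kd}/C$. Let $\sigma_0,\sigma_1$ be discs of radius $\rho$ with $\|\sigma_0-\sigma_1\|_\infty\leq\rho^{K_0}$, and put $\pi_e=(g_\bt^n\sigma_e)_*\Leb$. For small $\rho$, with probability at least $1-\exp(-\rho^{-c/4})$,
\[
Z:=\sum_{P\in\mathcal P}|\pi_0(P)-\pi_1(P)|\leq2\rho^{c/4}.
\]
\end{lemma}

\begin{proof}
By (P1), Lemma \ref{conc} applies with $x_*=\sigma_0(0)$. So it is enough to prove that $\mathbb E_*Z\leq Cn^2\rho^{1/3}$.

\emph{Step 1: reduction to an $L^2$ estimate.}
Let $\beta\colon M\times M\to[0,1]$ be a $C\rho^{-1/3}$-Lipschitz function that vanishes when the distance is at most $\rho^{1/3}$, and equals $1$ when it is at least $2\rho^{1/3}$. For a string of points $\bx=(x_0,\dots,x_n)$ put
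\[
u(\bx)=\prod_{l=1}^q\ \prod_{t\neq lm}\beta(x_t,x_{lm}).
\]
Define $\widetilde\pi_e$ like $\pi_e$, but giving each orbit the weight $u$. By Lemma \ref{rec}(b), the mass lost is at most $Cn^2\rho^{1/3}$. By the Cauchy--Schwarz inequality,
\[
Z\leq Cn^2\rho^{1/3}+Q^{1/2},\qquad Q=\sum_P\frac{(\widetilde\pi_0(P)-\widetilde\pi_1(P))^2}{\mu(P)}.
\]
We will show that $\mathbb E_*Q\leq C\rho$. Let $\Theta(x,y)=1/\mu(P)$ if $x$ and $y$ lie in the same $P$, and $\Theta(x,y)=0$ otherwise. Then $\int\Theta(\cdot,y)\,d\mu=1$, and
\begin{equation}\label{Q}
Q=\sum_{e,e'\in\{0,1\}}(-1)^{e+e'}\iint u(\bx)u(\by)\Theta(x_n,y_n)\,dz\,dz',
\end{equation}
where $\bx$ and $\by$ are the orbits of $\sigma_e(z)$ and $\sigma_{e'}(z')$.

\emph{Step 2: the first time away from the other orbit.}
Put
\[
\beta_l=\prod_t\beta(x_{lm},y_t),\qquad G_l=\prod_{l'\leq l}(1-\beta_{l'}),\qquad G_0=1.
\]
Insert the identity $1=G_q+\sum_{l=1}^q\beta_lG_{l-1}$ in \eqref{Q}. If $G_l\neq0$, then each of $x_m,\dots,x_{lm}$ lies within $2\rho^{1/3}$ of a point of $\by$. For fixed $\bt$ and $\by$, repeated use of Lemma \ref{product} with $\xi=\rho^2$, followed by Lemma \ref{rec}(a), gives
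\begin{equation}\label{G}
\int G_l\,dz\leq(Cn\rho^{1/3})^l\leq\rho^{l/4}.
\end{equation}
As $\Theta\leq C\rho^{-2Kd}$, the term with $G_q$ contributes at most $C\rho$.

\emph{Step 3: integration over one translation.}
We split the $l$th term by the partition of unity, setting
\[
F_{l,j}(\bx,\by)=\chi_j(x_{lm})\,\beta_lG_{l-1}\,u(\bx)u(\by).
\]
If $F_{l,j}\neq0$, then $x_{lm}$ is the only point of the two strings in $B_j$. By (P3), only non-frozen $j$ contribute. Fix such a $j$, the starting points $x,y$, and all parameters except $b_j$.

Let $g_0$ be the map with $b_j=0$, and let $\by^0$ be the $g_0$-orbit of $y$. For $p\in B(0,3)$ define a string $\bx(p)$ as follows, with $g',g''$ as in (P2). Up to time $lm$ it is the $g_0$-orbit of $x$. From time $lm+1$ on it is the $g_0$-orbit of $g'\psi_j(p)$. When $g_0^{lm}x$ is near the support of $\chi_j$, put $p(x)=U(\alpha_j)\psi_j^{-1}g''(g_0^{lm}x)$.

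Compare the true pair of orbits with the pair $(\bx(p(x)+b_j),\by^0)$. If $F_{l,j}$ is non-zero on either pair, then the two pairs coincide, by (P1) and (P2). Hence the mean of $F_{l,j}\Theta$ over $b_j$ is
\[
H(x)=\int F_{l,j}(\bx(p),\by^0)\ \Theta(x_n(p),y^0_n)\ \varpi(p-p(x))\,dp,
\]
which is zero when $\chi_j(g_0^{lm}x)=0$. The map $p\mapsto x_n(p)$ does not depend on $x$. It is the chart $\psi_j$ followed by a volume-preserving diffeomorphism. Therefore
\begin{equation}\label{jac}
\int\Theta(x_n(p),y_n^0)\,dp\leq C\rho^{-d}.
\end{equation}
Put $K_1=(k+1)(d+1)$ and $l_0=4K_1+4$.

\emph{Step 4: the terms with $l>l_0$.}
Since $\varpi\leq C\delta^{-d}$, inequality \eqref{jac} gives
\[
H(x)\leq\rho^{-K_1}\sup_pF_{l,j}(\bx(p),\by^0).
\]
If this supremum is positive, then $x_0,\dots,x_{lm}$ and $\by^0$ are true orbits for every value of $b_j$. So $H(x)\leq\rho^{-K_1}\chi_j(x_{lm})G_{l-1}$, where the right side is evaluated on the true orbits. Sum over $j$ and use \eqref{G}. The $l$th term contributes at most $C\rho^{(l-1)/4-K_1}\leq C\rho$ to $\mathbb E_*Q$.

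\emph{Step 5: the terms with $l\leq l_0$.}
Here we use the signs in \eqref{Q}. Only the first $lm+1$ points of $\bx(p)$ depend on $x$. These points and $\rho\,p(x)$ are $Ce^{\Gamma lm}$-Lipschitz functions of $x$. The function $F_{l,j}$ is $Cn^2/\rho$-Lipschitz, and $\varpi$ is $C\delta^{-d-1}$-Lipschitz. By \eqref{jac}, $H$ is $Ce^{\Gamma lm}\rho^{-K_1-2}$-Lipschitz.

We pair $H(\sigma_0(z))$ with $H(\sigma_1(z))$ and sum over the at most $C\rho^{-d}$ indices $j$. The contribution of the $l$th term is at most
\[
Ce^{\Gamma l_0m}\rho^{K_0-K_1-2-d}.
\]
This is at most $C\rho$ if $K_0=K_1+d+3+2\Gamma l_0/|\log\theta|$, a number that does not depend on $K$.
\end{proof}

For $g\in\V$ and a continuous function $\Phi$, let $A_\rho\Phi(x)=\int\Phi\circ\sigma\,d\Leb$, where $\sigma$ is a disc of $g$ of radius $\rho$ centered at $x$. This is a continuous function of $x$.

The bundle $E^u$ is H\"older continuous, uniformly on $\V$. By Lemma \ref{stab} with $g=g'$, we can therefore fix an integer $K$ with the following property. For small $\rho$, any two points at distance at most $\rho^K$ are centers of discs of radius $\rho$ that are $\rho^{K_0}/2$-close. Define
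\[
\osc_\rho\Phi=\sup\{|A_\rho\Phi(x)-A_\rho\Phi(y)|:\ \dist(x,y)\leq\rho^K\},
\]
and let $n(\rho)$ be the time given by Lemma \ref{two} for this $K$.

\begin{lemma}\label{feller}
For small $\rho$, with probability at least $1-\rho$, the map $g=g_\bt$ satisfies
\begin{equation}\label{osc}
\osc_\rho(\Phi\circ g^{n(\rho)})\leq3\osc_{\rho^2}\Phi+\rho^{c/5}\qquad\text{for all continuous }\Phi\colon M\to[0,1].
\end{equation}
\end{lemma}

\begin{proof}
Write $n=n(\rho)$ and $\Phi'=A_{\rho^2}\Phi$. We first check that
\begin{equation}\label{smooth}
|A_\rho(\Phi\circ g^n)-A_\rho(\Phi'\circ g^n)|\leq C\rho.
\end{equation}
The measure $(g^n\sigma)_*\Leb$ has a density on $g^n\sigma(\D)$ whose logarithm is $C$-Lipschitz. By the curvature bound, the leafwise kernel of $A_{\rho^2}$ is supported within distance $2\rho^2$ of the diagonal, and its integral in either variable is $1+O(\rho^2)$. So averaging multiplies the density by $1+O(\rho^2)$ outside the $2\rho^2$-neighborhood of the boundary. That neighborhood has mass at most $C\rho$. Both measures are probabilities, and \eqref{smooth} follows.

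With probability at least $1-\rho$, the conclusion of Lemma \ref{two} holds for all $\rho^{K_0}$-close pairs in the finite set of discs given by Lemma \ref{net}. Let $\dist(x,y)\leq\rho^K$, and replace the discs of $g$ at $x$ and $y$ by such a pair. Their images under $g^n$ move by less than $\rho^{2K}$. At that distance, and in particular on each element of $\mathcal P$, the function $\Phi'$ varies by at most $\osc_{\rho^2}\Phi$. Hence
\[
|A_\rho(\Phi'\circ g^n)(x)-A_\rho(\Phi'\circ g^n)(y)|\leq3\osc_{\rho^2}\Phi+2\rho^{c/4}.
\]
Together with \eqref{smooth}, this gives \eqref{osc}.
\end{proof}

\subsection{Proof of Proposition \ref{base}}

Choose $k\geq3$ so that $f\circ h$ lies in the given neighborhood whenever $h$ is smooth, conservative and $C^k$-close to the identity. Take $\rho_1$ small and put $\rho_{j+1}=\rho_j^2$. Let $h_j$ be independent random perturbations at the scales $\rho_j$. By \eqref{size}, the maps $h_1\circ\dots\circ h_j$ remain $C^k$-close to the identity and converge in $C^{k-1}$. So the maps $g_j=f\circ h_1\circ\dots\circ h_j$ lie in the given neighborhood and converge in $C^2$ to some $g_\infty\in\V$.

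Conditionally on all levels except the $j$th, $g_\infty$ has the form $f_1h_jf_2$ of Section~4. Condition \eqref{osc} is closed in $g$, and $\sum\rho_j<1$. By Lemma \ref{feller} and Fubini's theorem, we can choose the parameters so that $g_\infty$ satisfies \eqref{osc} at every scale $\rho_j$.

Let $\Phi\colon M\to[0,1]$ be Lipschitz and $T_j=n(\rho_1)+\dots+n(\rho_j)$. Iterating \eqref{osc}, we get
\begin{equation}\label{half}
\osc_{\rho_1}(\Phi\circ g_\infty^{T_j})\leq C3^j\rho_{j+1}\operatorname{Lip}\Phi+\sum_{l\geq1}3^{l-1}\rho_l^{c/5}<\frac12
\end{equation}
for all large $j$, provided that $\rho_1$ was chosen small.

We claim that $\mu$ is the only Gibbs $u$-state of $g_\infty$. Suppose that two distinct ergodic Gibbs $u$-states $\mu_1,\mu_2$ give positive measure to the same ball $B$ of diameter $\rho_1^K$. They are mutually singular, so there is a Lipschitz $\Phi\colon M\to[0,1]$ with $\int\Phi\,d\mu_1$ and $\int(1-\Phi)\,d\mu_2$ as small as we wish. By the bounds on the conditional densities and by invariance,
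\[
\int_BA_{\rho_1}(\Phi\circ g_\infty^{T_j})\,d\mu_1\leq C\int\Phi\,d\mu_1,
\]
and likewise for $1-\Phi$ and $\mu_2$. So, for every $j$, the function $A_{\rho_1}(\Phi\circ g_\infty^{T_j})$ takes a value below $1/4$ and a value above $3/4$ in $B$. This contradicts \eqref{half}.

The supports of the ergodic Gibbs $u$-states are therefore uniformly separated, and there are finitely many of them. They cover $M$, because $\mu$ is a Gibbs $u$-state. Since $M$ is connected, there is only one. This proves the claim.

The passage to large deviations is classical (compare \cite{D}); we include it because we need uniformity. Assume $\int\varphi\,d\mu=0$ and $|\varphi|\leq1$, and take $\eta>0$. For all large $p$ and every unstable leaf $W$ of $g_\infty$,
\[
\big|\{x\in W:\ |S_p^{g_\infty}\varphi(x)|\geq\epsilon p/8\}\big|\leq\eta.
\]
Otherwise, possibly after changing the sign of $\varphi$, we would have $S_p^{g_\infty}\varphi\geq\epsilon p/8$ on subsets of unit balls with volume at least $\eta/2$, for arbitrarily large $p$. Average the first $p$ iterates of the normalized volume on these subsets. Any limit is invariant and is bounded by a multiple of a Gibbs $u$-state, so it is itself a Gibbs $u$-state. It gives $\varphi$ a positive integral, contrary to the claim.

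Fix such a $p$. Unstable balls vary continuously with the map in the $C^1$ topology. So there are $\xi>0$ and a $C^2$ neighborhood of $g_\infty$ on which $X=\{|S_p^g\varphi|\geq\epsilon p/4\}$ satisfies $|(X\cap W)^\xi|\leq C\eta$ for every leaf $W$ of $g$. Take $\eta$ small. By Lemma \ref{freq} and \eqref{ac}, outside an exponentially small set, the $g^p$-orbit visits $X$ with frequency less than $\epsilon/4$. This gives the required estimate on that neighborhood, which contains $g_j$ for large $j$. \qed

\section{Proof of Theorems A, B and C}

We need one more fact: a perturbation of size $e^{-aN}$ cannot change the spectrum seen at time $N$. The argument is an elementary case of the avalanche principle of \cite{GS}.

\begin{lemma}\label{aval}
Let $a>0$, and let $g_N\in\V$ satisfy $\dist_{C^1}(g_N,f)\leq e^{-aN}$. Then $\frac1N\int L^i_N(g_N,x)\,d\mu\to\Lambda_i(f)$ for every $i$.
\end{lemma}

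\begin{proof}
Fix an integer $q>2+5\Gamma/a$. Put $n=\lfloor N/q\rfloor$, $g=g_N$ and $x_l=g^{ln}x$. By \eqref{lip}, the numbers $L^i_n(g,y)$, $L^i_{2n}(g,y)$ and $L^i_n(g,g^ny)$ differ by $o(1)$ from $L^i_n(f,y)$, $L^i_{2n}(f,y)$ and $L^i_n(f,f^ny)$, uniformly in $y$. Both maps preserve $\mu$, and $\Lambda_i(f,\cdot)$ is $f$-invariant. Hence each of
\[
\tfrac1nL^i_n(g,x_l),\qquad\tfrac1{2n}L^i_{2n}(g,x_l),\qquad\tfrac1nL^i_n(g,x_{l+1})
\]
differs from $\Lambda_i(f,x_l)$ by a function that tends to zero in measure. By induction on $l<q$, all of them converge in measure to $\Lambda_i(f,x)$. Passing to a subsequence of any given subsequence, we may assume convergence almost everywhere.

Suppose that $\Delta=\lambda_i(f,x)-\lambda_{i+1}(f,x)>0$, and let $G_l=\wedge^iDg^n_{x_l}$. The ratio of the two largest singular values of $G_l$ is $e^{n\Delta+o(n)}$. So $G_l/\|G_l\|=R_l+O(e^{-n\Delta/2})$, where $R_l$ has rank one and norm one. The limit at time $2n$ gives $\|R_{l+1}R_l\|=e^{o(n)}$. Since these maps have rank one,
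\[
\|R_{q-1}\cdots R_0\|=\prod_{l<q-1}\|R_{l+1}R_l\|=e^{o(n)}.
\]
As $q$ is fixed, the errors are negligible, and $\frac1NL^i_N(g,x)\to\Lambda_i(f,x)$. This limit also holds for $i=0$ and $i=d$.

Between consecutive indices of these kinds, $i\mapsto\Lambda_i(f,x)$ is affine, while $i\mapsto L^i_N(g,x)$ is concave. This gives the lower bound for the remaining $i$, and submultiplicativity gives the upper bound. We conclude by bounded convergence.
\end{proof}

\begin{proof}[Proof of Theorem C]
Apply Proposition \ref{growth}, choose $g_N\in\mathcal N$, and put $\varphi_i=\frac1NL^i_N(g_N,\cdot)$. By Lemma \ref{aval}, we can fix $N$ so that $|\int\varphi_i\,d\mu-\Lambda_i(f)|<\epsilon$ for all $i$. Shrink $\mathcal N$ around $g_N$ so that $|\frac1NL^i_N(g,\cdot)-\varphi_i|<\epsilon$ for $g\in\mathcal N$.

Cut an orbit segment into blocks of length $N$, starting at each of the times $0,\dots,N-1$, and average over these $N$ choices. Submultiplicativity gives, for all $i$ and $x$,
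\[
L^i_n(g,x)\leq S^g_n\varphi_i(x)+\epsilon n+CN.
\]
For $i\in I$, Proposition \ref{growth} gives in the same way
\[
L^i_n(g,x)\geq S^g_n\varphi_i(x)-2\epsilon n-CN
\]
outside a set of exponentially small measure. Now apply Proposition \ref{base} to the map $g_N$, the neighborhood $\mathcal N$ and the functions $\varphi_i$. On the resulting open set the theorem holds with $5\epsilon$ in place of $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorems A and B]
We work in $PH^\infty_*(M)$ or in $\mathcal B^r_*(M)$. For Theorem B we work on an open set where $d_u$ and $d_c$ are constant. For $i\in I$, let $\mathcal O_i$ be the open set of maps that have a neighborhood on which $\Lambda_i$ is H\"older. We claim that
\begin{equation}\label{claim}
\Delta:=\lambda_i(f)-\lambda_{i+1}(f)>0\quad\Longrightarrow\quad f\in\overline{\mathcal O_i}\qquad(i\in I,\ 0<i<d).
\end{equation}

Take $\mathcal N\subset\V$ from Theorem C with $\epsilon=\Delta/8$. Let $s_1\geq\dots\geq s_d$ denote singular values. We have $\log(s_i/s_{i+1})(Dg^l_x)=(2L^i_l-L^{i-1}_l-L^{i+1}_l)(g,x)$. So, for $g\in\mathcal N$ and outside a set of measure $Ce^{-bn}$,
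\begin{equation}\label{gap}
s_{i+1}(Dg^l_x)\leq e^{-l\Delta/2}s_i(Dg^l_x)\qquad\text{for all }l\geq n.
\end{equation}

For such $x$, let $E_l(g,x)$ be the span of the $d-i$ least expanded singular directions of $Dg^l_x$. A unit vector of $E_l$ has image of norm at most $Cs_{i+1}(Dg^l_x)$ under $Dg^{l+1}_x$. Its component orthogonal to $E_{l+1}$ is expanded by at least $s_i(Dg^l_x)/C$. Hence $\dist(E_l,E_{l+1})\leq Ce^{-l\Delta/2}$.

The limit $E_\infty(g,x)$ therefore exists almost everywhere. It is the sum of the Oseledets spaces of the $d-i$ smallest exponents. As $\Lambda_d=0$,
\[
\Lambda_i(g)=-\int\log\big|\det(Dg_x|E_\infty(g,x))\big|\,d\mu.
\]

Let $g,g'\in\mathcal N$ be at $C^1$ distance $\eta$, and let $x$ satisfy \eqref{gap} for both maps. The same argument, together with \eqref{lip}, gives
\[
\dist(E_n(g,x),E_n(g',x))\leq C(e^{-n\Delta/2}+e^{2\Gamma n}\eta).
\]
It follows that
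\[
|\Lambda_i(g)-\Lambda_i(g')|\leq C\big(e^{-bn}+e^{-n\Delta/2}+e^{2\Gamma n}\eta\big).
\]
Taking $n=\lceil|\log\eta|/(4\Gamma)\rceil$, we obtain a H\"older estimate on $\mathcal N$. Since $\mathcal N$ can be found in any neighborhood of $f$, this proves \eqref{claim}.

Let $\mathcal U$ be the complement of $\bigcup_{i\in I}\partial\mathcal O_i$. It is open and dense. Take a point of $\mathcal U$ and $i\in I$. On some neighborhood of that point, either $\Lambda_i$ is H\"older or, by \eqref{claim}, $2\Lambda_i=\Lambda_{i-1}+\Lambda_{i+1}$ identically.

The first alternative holds at both endpoints of $I$. Indeed, $\Lambda_0=\Lambda_d=0$, and at any other endpoint domination forces a gap. Thus, near each point of $\mathcal U$, every $\Lambda_i$ with $i\in I$ is a fixed convex combination of two H\"older functions. Since $\lambda_j=\Lambda_j-\Lambda_{j-1}$, both theorems follow.
\end{proof}

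\end{document}
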